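\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[T1]{fontenc}
\usepackage[a4paper,total={16cm,23cm}]{geometry}
\setlist[enumerate,1]{label={\textup{(\roman*)}}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\norm}[1]{\lVert #1 \rVert}

\begin{document}

\title[Grothendieck's theorem for spaces of measurable operators]{On Grothendieck's theorem for rearrangement-invariant spaces of measurable operators}
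\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Grothendieck's inequality for symmetric quasi-Banach spaces of measurable operators over arbitrary semifinite von Neumann algebras. In particular, every bounded operator from the noncommutative version of a $2$-convex symmetric space into a Banach space of cotype $2$ factors through a Hilbert space. This answers two questions of Lust-Piquard and Xu. The proof rests on a representation theorem that requires no duality. The same theorem leads to a noncommutative version of Krivine's theorem and to a deterministic formula for Rademacher averages in spaces of finite concavity.
\end{abstract}

\maketitle

\section{Introduction}

A rearrangement-invariant function space $E$ and a semifinite von Neumann algebra $\M$ together determine a space $E(\M)$ of measurable operators. Much work has gone into deciding which theorems on function lattices remain true for these spaces, see for example \cite{Cad19}, \cite{HS}, \cite{KS}, \cite{LMS}, \cite{LPX}, \cite{Suk}, and the surveys \cite{CK} and \cite{PX}. One reason why the classical proofs often fail is that they localise. Finitely many elements of a Banach lattice lie in the ideal generated by their square function, and this ideal is a space of continuous functions. This is how Krivine \cite{Kri} carried Grothendieck's theorem over to all Banach lattices (see also \cite[Theorem~1.f.14]{LT}).

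In this paper we construct a substitute for this localisation in $E(\M)$. Our main application is Grothendieck's theorem itself, and we begin with the history of that problem.

For $C^*$-algebras, and thus for $E=L^\infty$, the theorem was proved by Pisier \cite{Pis78} under an approximability assumption and by Haagerup \cite{Haa} in general. Pisier \cite{Pis86} then showed that every operator from a $C^*$-algebra into a space of cotype $2$ factors through a Hilbert space. For $2$-convex $E$, the little Grothendieck theorem, which concerns operators with values in a Hilbert space, is due to Lust-Piquard \cite{LP92} for ideals of compact operators and to Lust-Piquard and Xu \cite{LPX} for general $\M$. The latter paper poses the following questions \cite[Problems~1.5 and~1.6]{LPX}. Let $E$ and $F$ be $2$-convex with constant one, and denote their $2$-concavifications by $E_{(2)}$ and $F_{(2)}$. Does every bounded bilinear form $V$ on $E(\M)\times F(\N)$ satisfy
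\begin{equation}\label{EqIntro}
	|V(x,y)|\le K\norm{V}\,\phi(x^*x+xx^*)^{1/2}\,\psi(y^*y+yy^*)^{1/2}
\end{equation}
for some positive functionals $\phi\in E_{(2)}(\M)^*$ and $\psi\in F_{(2)}(\N)^*$ of norm one? More generally, does every bounded operator from $E(\M)$ into a Banach space of cotype $2$ factor through a Hilbert space?

Kwapie\'n's theorem \cite{Kwa} gives the factorisation when $E(\M)$ has type $2$, and Pisier's theorem \cite{Pis80} gives it for operators that can be approximated by operators of finite rank. The first assumption excludes, for instance, the weak spaces $L^{p,\infty}$ with $p>2$, and the second is not available over a general algebra. To our knowledge, both questions have remained open. We answer them affirmatively in Theorem~\ref{TheoremFactorisation}, with an absolute constant in \eqref{EqIntro}. The underlying inequalities, given in Theorem~\ref{TheoremGrothendieck}, hold for all symmetric quasi-Banach spaces. They need neither convexity nor separability nor the Fatou property.

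Our use of pointwise estimates up to a dilation follows the work of Musilov\'a, Nekvinda, Pe\v sa, and Tur\v cinov\'a \cite{MNPT} on spaces for which K\"othe duality is unavailable. They prove the Luxemburg representation theorem by means of an explicit operator. In the atomic case this operator is assembled from blocks of the rearrangement and is estimated pointwise, at the price of a splitting into two parts \cite[Theorem~3.1]{MNPT}. They also show that, in weak Marcinkiewicz spaces, duality may be replaced by discarding a set of controlled measure \cite[Theorem~4.13]{MNPT}. Our construction has analogues of these two devices. By discarding a projection of controlled trace, we assign to a finite sequence $\bx=(x_i)$ of operators a non-increasing function $\kappa(\bx)$. In Theorem~\ref{TheoremRepresentation} we then assemble from blocks a linear map on the von Neumann algebra $\ell^\infty(\Z;\M)$. It sends a row and column contraction to $\bx$, and the rearrangements of its values are dominated pointwise, up to a constant and a dilation, by any prescribed strict majorant of $\kappa(\bx)$. The construction does not involve $E$.

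Several other ingredients have precedents. Two-sided compressions have been used for weak type estimates since Cuculescu \cite{Cuc}, and triangular decompositions along a chain of projections appear in Randrianantoanina's work \cite{Ran}. Dirksen and Ricard \cite{DR} compress a sequence in order to apply an inequality valid in $L^\infty$. The closest earlier result is Cadilhac's factorisation $x_i=\alpha u_i+u_i\beta$ of bounded, finitely supported operators \cite{Cad19}, in which $\alpha$ and $\beta$ are controlled through $K$-functionals. It provides a representation of a similar kind for such sequences, although we are not aware of its having been applied to the questions above. These operators are not dense in spaces such as $L^{p,\infty}(\M)$, whereas our theorem covers all measurable operators.

The representation has two further applications, for which the target space has to be normed and to have the Fatou property. The first is the noncommutative form of Krivine's theorem (Theorem~\ref{TheoremKrivine}): every bounded operator $T\colon E(\M)\to F(\N)$ satisfies
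\begin{equation*}
	\norm{\kappa(Tx_1,\dots,Tx_n)}_F\le C\norm{T}\,\norm{\kappa(x_1,\dots,x_n)}_E .
\end{equation*}
For commutative algebras $\kappa$ is the rearrangement of the square function, so this is the classical statement up to the value of the constant. The second concerns \cite[Problem~1.4]{LPX}, which asks for a deterministic equivalent of $\Ex\norm{\sum\varepsilon_ix_i}_{E(\M)}$ when $E$ has finite concavity. We show in Theorem~\ref{TheoremRademacher} that $\norm{\kappa(\bx)}_E$ is one. This should be compared with \cite{Cad18}, \cite{Cad19}, and \cite{LMS}, where the random variables are placed inside the norm by passing to a tensor product algebra. In particular, \cite{Cad19} contains a deterministic equivalent for sums of that kind with free coefficients.

\section{Preliminaries}

This section fixes the notation and states the known results that we use. All spaces are complex. The letters $\M$ and $\N$ stand for von Neumann algebras with normal semifinite faithful traces, both denoted by $\tau$. Finite sequences are written in bold, as in $\bx=(x_1,\dots,x_n)$, and operations on them are performed entrywise. The $\varepsilon_i$ are independent symmetric signs, and $|A|$ is the Lebesgue measure of $A\subseteq(0,\infty)$.

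\subsection{Non-increasing rearrangement}
Our reference here is \cite{FK}. The $\tau$-measurable operators form a complete topological $*$-algebra $L^0(\M)$ under convergence in measure, and its positive cone is closed.

\begin{definition}
	The non-increasing rearrangement of $x\in L^0(\M)$ is the function $\mu(x)$ given for $t>0$ by
	\begin{equation*}
		\mu(t;x)=\inf\{\norm{xe};\ e\in\M\text{ is a projection},\ \tau(1-e)\le t\}.
	\end{equation*}
\end{definition}

For functions this is the usual rearrangement. We have $\mu(x^*)=\mu(x)$ and
\begin{equation}\label{EqSubadditive}
	\mu(s+t;x+y)\le\mu(s;x)+\mu(t;y).
\end{equation}
The functional $x\mapsto\int_0^t\mu(x)$ is subadditive and lower semicontinuous for convergence in measure. We write $x\prec y$ if $\int_0^t\mu(x)\le\int_0^t\mu(y)$ for all $t>0$. We also use that $\tau(1-\bigwedge_je_j)\le\sum_j\tau(1-e_j)$ for projections $e_j$.

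\subsection{Symmetric norms and quasinorms}

\begin{definition}
	A symmetric quasi-Banach space is a non-zero subspace $E\subseteq L^0(0,\infty)$ with a complete quasinorm such that $g\in E$ and $\mu(f)\le\mu(g)$ imply $f\in E$ and $\norm{f}_E\le\norm{g}_E$. The constant in its quasi-triangle inequality is denoted by $C_E$. If $C_E=1$, we call $E$ a symmetric Banach space. We put
	\begin{equation*}
		E(\M)=\{x\in L^0(\M);\ \mu(x)\in E\},\qquad\norm{x}_{E(\M)}=\norm{\mu(x)}_E.
	\end{equation*}
\end{definition}

The space $E(\M)$ is a quasi-Banach space \cite{Suk}, and it is a Banach space when $E$ is one \cite{KS}. The class of symmetric quasi-Banach spaces contains the rearrangement-invariant (r.i.) quasi-Banach function spaces over $(0,\infty)$ considered in \cite{MNPT}.

Let $D_sg(t)=g(st)$. If $g\in E$ is non-negative and non-increasing, then $D_{1/2}g$ is equimeasurable with the sum of two disjointly supported copies of $g$. Hence
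\begin{equation}\label{EqDilation}
	\norm{D_{1/2}g}_E\le2C_E\norm{g}_E .
\end{equation}
Thus $E$ contains every $\chi_{(0,m)}$. Being complete, it also contains a strictly positive non-increasing function, namely $\sum_mc_m\chi_{(0,m)}$ with sufficiently small $c_m>0$.

We reserve the term \emph{r.i.~Banach function space} for spaces over $(0,\infty)$ in the sense of \cite{BS}, which have the Fatou property. For such a space $F$, with associate space $F'$, we need three facts from \cite[Chapter~2, Section~4]{BS} and \cite{FK}. Firstly, $f\prec g$ implies $\norm{f}_F\le\norm{g}_F$. Secondly,
\begin{equation}\label{EqAssociate}
	\norm{f}_F=\sup\Big\{\int_0^\infty\mu(f)\,w;\ w=\sum_{j=1}^Jc_j\chi_{(0,t_j)},\ c_j,t_j\in(0,\infty),\ \norm{w}_{F'}\le1\Big\}.
\end{equation}
Thirdly, $F(\N)\subseteq L^1(\N)+\N$ and $|\tau(yz)|\le\norm{y}_{F(\N)}\norm{z}_{F'(\N)}$.

A symmetric Banach space $E$ is $2$-convex with constant one if $\norm{(\sum|f_i|^2)^{1/2}}_E^2\le\sum\norm{f_i}_E^2$ for all finite sequences. In that case $\norm{f}_{E_{(2)}}=\norm{|f|^{1/2}}_E^2$ defines a symmetric Banach space $E_{(2)}$. For $1\le q<\infty$, the space $E$ is $q$-concave with constant $M$ if $(\sum\norm{f_i}_E^q)^{1/q}\le M\norm{(\sum|f_i|^q)^{1/q}}_E$ for all finite sequences.

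\subsection{Grothendieck's theorem for $C^*$-algebras}
For a finite sequence $\bu$ in a $C^*$-algebra, put
\begin{equation*}
	\norm{\bu}_{RC}=\max\Big\{\Big\lVert\sum u_iu_i^*\Big\rVert^{1/2},\ \Big\lVert\sum u_i^*u_i\Big\rVert^{1/2}\Big\}.
\end{equation*}
We use the same symbol for sequences in $L^0(\M)$, with the value $\infty$ if some entry is unbounded. Note that $\norm{e\bu e}_{RC}\le\norm{\bu}_{RC}$ for every projection $e$. Under the pairing $\langle\bx,\bu\rangle=\sum\tau(x_iu_i)$, the space $(\M^n,\norm{\cdot}_{RC})$ is the dual of $L^1(\M)^n$ equipped with the norm
\begin{equation*}
	\norm{\bx}_{R+C}=\inf_{\bx=\by+\bz}\Big\{\tau\Big(\Big(\sum y_iy_i^*\Big)^{1/2}\Big)+\tau\Big(\Big(\sum z_i^*z_i\Big)^{1/2}\Big)\Big\}.
\end{equation*}

The three parts of the next theorem are due to Haagerup \cite{Haa}, Pisier \cite{Pis86}, and Lust-Piquard and Pisier \cite{LPP}, respectively. See also the survey \cite{Pis12}.

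\begin{theorem}\label{TheoremCstar}
	Let $\A$ and $\B$ be $C^*$-algebras, $\bu\in\A^n$, and $\bv\in\B^n$.
	\begin{enumerate}
		\item\label{Cstar1} Every bounded bilinear form $V$ on $\A\times\B$ satisfies
		\begin{equation*}
			\sum|V(u_i,v_i)|\le2\norm{V}\,\norm{\bu}_{RC}\norm{\bv}_{RC}.
		\end{equation*}
		\item\label{Cstar2} Every bounded linear operator $T$ from $\A$ into a Banach space $Y$ of cotype $2$ satisfies
		\begin{equation*}
			\Big(\sum\norm{Tu_i}^2\Big)^{1/2}\le\gamma_Y\norm{T}\,\norm{\bu}_{RC},
		\end{equation*}
		where $\gamma_Y$ depends only on the cotype $2$ constant of $Y$.
		\item\label{Cstar3} There is an absolute constant $\beta$ such that, for all $\phi_1,\dots,\phi_n\in\A^*$,
		\begin{equation*}
			\Big|\sum\phi_i(u_i)\Big|\le\beta\,\norm{\bu}_{RC}\ \Ex\Big\lVert\sum\varepsilon_i\phi_i\Big\rVert .
		\end{equation*}
	\end{enumerate}
\end{theorem}

In Section~\ref{SectionRademacher} we also need the upper Khintchine inequality (\cite{LPP}, \cite{PX}). For $2\le r<\infty$ there is a constant $B_r$ such that
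\begin{equation}\label{EqKhintchine}
	\Big(\Ex\Big\lVert\sum\varepsilon_ix_i\Big\rVert_r^r\Big)^{1/r}\le B_r\max\Big\{\Big\lVert\Big(\sum x_ix_i^*\Big)^{1/2}\Big\rVert_r,\ \Big\lVert\Big(\sum x_i^*x_i\Big)^{1/2}\Big\rVert_r\Big\}
\end{equation}
for all $x_i\in L^r(\M)$.

\section{Representation theorem}\label{SectionRepresentation}

Here we represent a finite sequence of measurable operators as the image of a row and column contraction. The size of the representing map will be governed by the following function.

\begin{definition}
	The joint rearrangement of $\bx\in L^0(\M)^n$ is the function $\kappa(\bx)$ given for $t>0$ by
	\begin{equation*}
		\kappa(t;\bx)=\inf\{\norm{e\bx e}_{RC};\ e\in\M\text{ is a projection},\ \tau(1-e)\le t\}.
	\end{equation*}
	The square function of $\bx$ is $[\bx]=\big(\sum(x_i^*x_i+x_ix_i^*)\big)^{1/2}$.
\end{definition}

Both $\sum ex_i^*ex_ie$ and $\sum ex_iex_i^*e$ are dominated by $e[\bx]^2e$. Therefore $\norm{e\bx e}_{RC}\le\norm{[\bx]e}$, and so
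\begin{equation}\label{EqSquare}
	\kappa(\bx)\le\mu([\bx]).
\end{equation}
In particular, $\kappa(\bx)$ is finite. By \eqref{EqSubadditive} and \eqref{EqDilation}, it belongs to $E$ whenever all the $x_i$ belong to $E(\M)$.

If $\M$ is commutative, then $\kappa(\bx)$ is the rearrangement of $(\sum|x_i|^2)^{1/2}$. In general it can be much smaller than $\mu([\bx])$. For the matrix units $x_i=e_{i1}$, $1\le i\le n$, we have $\kappa(\bx)\le\sqrt n\,\chi_{(0,1)}$, while $[\bx]$ has trace at least $n$.

Let $\ell^\infty(\Z;\M)$ be the von Neumann algebra of bounded families $u=(u(k))_{k\in\Z}$ in $\M$.

\begin{theorem}\label{TheoremRepresentation}
	Let $\bx\in L^0(\M)^n$, and let $g\colon(0,\infty)\to(0,\infty)$ be a non-increasing function such that $\kappa(t;\bx)<g(t)$ for all $t>0$. Put $\A=\ell^\infty(\Z;\M)$. Then there are a linear map $S\colon\A\to L^0(\M)$ and a sequence $\bu\in\A^n$ such that $\norm{\bu}_{RC}\le1$, $S\bu=\bx$, and
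	\begin{equation}\label{EqPointwise}
		\mu(8t;Su)\le8\,g(t)\,\norm{u}\qquad\text{for all }u\in\A\text{ and }t>0.
	\end{equation}
\end{theorem}

In the terminology of \cite{MNPT}, the estimate \eqref{EqPointwise} bounds $S$ with respect to the weak Marcinkiewicz functional with weight $1/D_{1/8}g$. For the proof, we first arrange the projections from the definition of $\kappa$ into a chain.

\begin{lemma}\label{LemmaChain}
	Let $\bx$ and $g$ be as in Theorem~\ref{TheoremRepresentation} and put $d_k=|\{g>2^k\}|\in[0,\infty]$. There is a non-decreasing family of projections $(e_k)_{k\in\Z}$ in $\M$ such that
	\begin{equation}\label{EqChain}
		\norm{e_k\bx e_k}_{RC}\le2^k\qquad\text{and}\qquad\tau(1-e_k)\le4d_k\qquad\text{for all }k\in\Z.
	\end{equation}
\end{lemma}

\begin{proof}
	For $j\in\Z$ choose a projection $q_j$ with $\tau(1-q_j)\le2^j$ and $\norm{q_j\bx q_j}_{RC}\le g(2^j)$. The projections $f_j=\bigwedge_{l\le j}q_l$ decrease as $j$ increases, and
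	\begin{equation*}
		\tau(1-f_j)\le2^{j+1},\qquad\norm{f_j\bx f_j}_{RC}\le g(2^j).
	\end{equation*}
	Put $J_k=\{j\in\Z;\ g(2^j)\le2^k\}$ and $e_k=\bigvee_{j\in J_k}f_j$. The sets $J_k$, and hence the projections $e_k$, increase with $k$. Since $g$ is non-increasing, there are three possibilities.

	If $J_k$ is empty, then $e_k=0$ and $d_k=\infty$, so \eqref{EqChain} holds.

	If $J_k$ has a least element $j$, then $e_k=f_j$, which gives the first inequality. Moreover $g(2^{j-1})>2^k$, so $d_k\ge2^{j-1}$ and $\tau(1-e_k)\le2^{j+1}\le4d_k$.

	If $J_k=\Z$, then $e_k=1$, because $f_j\to1$ in measure as $j\to-\infty$. Passing to the limit in $\sum_if_jx_i^*f_jx_if_j\le4^k$ gives $\sum x_i^*x_i\le4^k$. In the same way $\sum x_ix_i^*\le4^k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TheoremRepresentation}]
	Let $e_k$ be given by Lemma~\ref{LemmaChain} and put $p_k=e_k-e_{k-1}$. Since $g$ is finite, $d_k\to0$ and thus $\tau(1-e_k)\to0$ as $k\to\infty$. For $u\in\A$ define
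	\begin{equation*}
		S_1u=\sum_{k\in\Z}2^kp_k\,u(k)\,e_k,\qquad S_2u=\sum_{k\in\Z}2^ke_{k-1}\,u(k)\,p_k,\qquad S=S_1+S_2.
	\end{equation*}
	The parts of these series with $k\le0$ converge in the operator norm. Any finite sum of terms with $k>m$ is annihilated by $e_m$, from the left in the first series and from the right in the second. Hence the parts with $k>0$ are Cauchy in measure. It follows that $S_1$ and $S_2$ are well-defined linear maps into $L^0(\M)$.

	Next we prove \eqref{EqPointwise}. We have $e_mp_k=p_k$ for $k\le m$ and $e_mp_k=0$ for $k>m$, so
	\begin{equation}\label{EqBlocks}
		\max\{\norm{e_m\,S_1u},\ \norm{(S_2u)\,e_m}\}\le\sum_{k\le m}2^k\norm{u}=2^{m+1}\norm{u}.
	\end{equation}
	Given $t>0$, choose $m$ with $2^{m-1}<g(t)\le2^m$. Then $d_m\le t$, whence $\tau(1-e_m)\le4t$. Consequently, both $\mu(4t;S_1u)$ and $\mu(4t;S_2u)$ are at most $2^{m+1}\norm{u}\le4g(t)\norm{u}$. Now \eqref{EqPointwise} follows from \eqref{EqSubadditive}.

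	Finally, put $u_i(k)=2^{-k}e_kx_ie_k$. The operations in $\A$ are coordinatewise, so
	\begin{equation*}
		\norm{\bu}_{RC}=\sup_k2^{-k}\norm{e_k\bx e_k}_{RC}\le1.
	\end{equation*}
	The sum of the $k$-th terms of $S_1u_i$ and $S_2u_i$ is
	\begin{equation}\label{EqTelescope}
		x_{i,k}:=p_kx_ie_k+e_{k-1}x_ip_k=e_kx_ie_k-e_{k-1}x_ie_{k-1}.
	\end{equation}
	The sum of these operators over $-m<k\le m$ equals $e_mx_ie_m-e_{-m}x_ie_{-m}$. The first term tends to $x_i$ in measure, and the second has norm at most $2^{-m}$. Therefore $Su_i=x_i$.
\end{proof}

As the estimate is pointwise, it passes to every symmetric quasinorm. From now on we write $K_E=64\,C_E^4$.

\begin{corollary}\label{CorollaryRepresentation}
	Let $E$ be a symmetric quasi-Banach space, $\bx\in E(\M)^n$, and $\delta>0$. Then there are a von Neumann algebra $\A$, a bounded linear operator $S\colon\A\to E(\M)$, and $\bu\in\A^n$ such that
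	\begin{equation*}
		\norm{\bu}_{RC}\le1,\qquad S\bu=\bx,\qquad\norm{S}\le K_E\norm{\kappa(\bx)}_E+\delta.
	\end{equation*}
\end{corollary}

\begin{proof}
	Take a strictly positive non-increasing $h\in E$ and apply Theorem~\ref{TheoremRepresentation} with $g=\kappa(\bx)+h$. By \eqref{EqPointwise} and \eqref{EqDilation},
	\begin{equation*}
		\norm{S}\le8\norm{D_{1/8}g}_E\le8(2C_E)^3C_E\big(\norm{\kappa(\bx)}_E+\norm{h}_E\big).
	\end{equation*}
	The quasinorm of $h$ may be taken arbitrarily small.
\end{proof}

\begin{remark}\label{RemarkConstant}
	If only the square function is of interest, one can take $e_k=\chi_{[0,2^k]}([\bx])$ in the construction. Then $\tau(1-e_m)\le t$ whenever $\mu(t;[\bx])\le2^m$, and \eqref{EqBlocks} gives $\mu(S_ju)\le4\norm{u}\mu([\bx])$ for $j=1,2$. For a symmetric Banach space $E$ this yields $\norm{S}\le8\norm{[\bx]}_{E(\M)}$.
\end{remark}

\section{Grothendieck's theorem and its consequences}

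We now compose the representation with the results on $C^*$-algebras. We start with the inequalities, which hold with no assumption on the symmetric spaces.

\begin{theorem}\label{TheoremGrothendieck}
	Let $E$ and $F$ be symmetric quasi-Banach spaces, $\bx\in E(\M)^n$, and $\by\in F(\N)^n$.
	\begin{enumerate}
		\item\label{GT1} Every bounded bilinear form $V$ on $E(\M)\times F(\N)$ satisfies
		\begin{equation*}
			\sum|V(x_i,y_i)|\le2K_EK_F\norm{V}\,\norm{\kappa(\bx)}_E\,\norm{\kappa(\by)}_F .
		\end{equation*}
		\item\label{GT2} Every bounded linear operator $T$ from $E(\M)$ into a Banach space $Y$ of cotype $2$ satisfies
		\begin{equation*}
			\Big(\sum\norm{Tx_i}^2\Big)^{1/2}\le\gamma_YK_E\norm{T}\,\norm{\kappa(\bx)}_E .
		\end{equation*}
	\end{enumerate}
	In particular, both inequalities hold with $\norm{[\bx]}_{E(\M)}$ and $\norm{[\by]}_{F(\N)}$ in place of $\norm{\kappa(\bx)}_E$ and $\norm{\kappa(\by)}_F$.
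\end{theorem}

\begin{proof}
	Fix $\delta>0$ and write $\bx=S\bu$ and $\by=R\bv$ as in Corollary~\ref{CorollaryRepresentation}, where $S\colon\A\to E(\M)$ and $R\colon\B\to F(\N)$. The bilinear form $(u,v)\mapsto V(Su,Rv)$ on $\A\times\B$ has norm at most $\norm{V}\norm{S}\norm{R}$. The operator $TS\colon\A\to Y$ has norm at most $\norm{T}\norm{S}$. Apply parts \ref{Cstar1} and \ref{Cstar2} of Theorem~\ref{TheoremCstar} to them and let $\delta\to0$. The last statement follows from \eqref{EqSquare}.
\end{proof}

\subsection{Factorisation for $2$-convex spaces}
The next theorem answers \cite[Problems~1.5 and~1.6]{LPX}. It follows from Theorem~\ref{TheoremGrothendieck} by the separation argument customary in this subject (see \cite{Pis12}), which we give in full.

\begin{theorem}\label{TheoremFactorisation}
	Let $E$ and $F$ be symmetric Banach spaces that are $2$-convex with constant one.
	\begin{enumerate}
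		\item\label{Fact1} For every bounded bilinear form $V$ on $E(\M)\times F(\N)$ there are positive functionals $\phi\in E_{(2)}(\M)^*$ and $\psi\in F_{(2)}(\N)^*$ of norm one such that \eqref{EqIntro} holds for all $x\in E(\M)$ and $y\in F(\N)$, with an absolute constant $K$.
		\item\label{Fact2} For every bounded linear operator $T$ from $E(\M)$ into a Banach space $Y$ of cotype $2$ there is a positive functional $\phi\in E_{(2)}(\M)^*$ of norm one such that
		\begin{equation*}
			\norm{Tx}\le64\,\gamma_Y\norm{T}\,\phi(x^*x+xx^*)^{1/2}\qquad\text{for all }x\in E(\M).
		\end{equation*}
		In particular, $T$ factors through a Hilbert space.
	\end{enumerate}
\end{theorem}

\begin{proof}
	Let $P_E$ be the set of positive functionals of norm at most one on the Banach space $E_{(2)}(\M)$. It is convex and weak$^*$ compact. We claim that
	\begin{equation}\label{EqNorming}
		\norm{[\bx]}_{E(\M)}^2=\norm{[\bx]^2}_{E_{(2)}(\M)}=\max_{\phi\in P_E}\phi([\bx]^2).
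	\end{equation}
	The first equality is the definition of $E_{(2)}$. For the second, note that $\rho(b)=\norm{b_+}_{E_{(2)}(\M)}$ is sublinear on self-adjoint elements. Indeed, if $p$ is the support of $(b+c)_+$, then $(b+c)_+\le p(b_++c_+)p$. By the Hahn--Banach theorem there is a real-linear $\phi\le\rho$ that agrees with $\rho$ at $[\bx]^2$. It is positive, because $\rho$ vanishes on negative elements. Its complex-linear extension has norm at most one, because taking real parts does not increase the norm. This proves \eqref{EqNorming}.

	To prove \ref{Fact1}, assume that $\norm{V}=1$ and put $K=2\cdot64^2$. For finite sequences $\bx$ and $\by$ of equal length, consider the function
	\begin{equation*}
		\Phi_{\bx,\by}(\phi,\psi)=\frac K2\big(\phi([\bx]^2)+\psi([\by]^2)\big)-\sum|V(x_i,y_i)|
	\end{equation*}
	on $P_E\times P_F$. These functions are affine and continuous. They form a convex cone, as one sees by concatenating and rescaling the sequences. By Theorem~\ref{TheoremGrothendieck}, \eqref{EqNorming}, and the inequality between the arithmetic and geometric means, none of them is negative everywhere. We separate this cone from the open cone of strictly negative continuous functions. This gives a Radon probability measure on $P_E\times P_F$ for which every $\Phi_{\bx,\by}$ has a non-negative integral. Its barycentre $(\phi,\psi)$ satisfies
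	\begin{equation*}
		|V(x,y)|\le\frac K2\big(\phi(x^*x+xx^*)+\psi(y^*y+yy^*)\big).
	\end{equation*}
	Replacing $(x,y)$ by $(sx,s^{-1}y)$ and taking the infimum over $s>0$, we obtain \eqref{EqIntro}. Neither functional is zero, and normalising them only increases the right-hand side.

	The inequality in \ref{Fact2} is obtained in the same way from the functions
	\begin{equation*}
		\phi\mapsto(64\gamma_Y\norm{T})^2\phi([\bx]^2)-\sum\norm{Tx_i}^2
	\end{equation*}
	on $P_E$. Finally, $x\mapsto\phi(x^*x+xx^*)^{1/2}$ is a Hilbertian seminorm bounded by $\sqrt2\norm{x}_{E(\M)}$, and $T$ factors through the associated Hilbert space.
\end{proof}

If Remark~\ref{RemarkConstant} is used in place of Corollary~\ref{CorollaryRepresentation}, the same proof gives $K=128$ in \ref{Fact1} and $8\gamma_Y$ in \ref{Fact2}. We do not know the best constants.

\subsection{Krivine's theorem}
Our next aim is a converse of Corollary~\ref{CorollaryRepresentation}, which shows that $\norm{\kappa(\bx)}_E$ is the correct measure of the size of a sequence. It also yields the following noncommutative version of Krivine's theorem. K\"othe duality enters here, but only for the target space.

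\begin{theorem}\label{TheoremKrivine}
	There is an absolute constant $C$ such that the following holds for every r.i.~Banach function space $F$.
	\begin{enumerate}
		\item\label{Kr1} If $\A$ is a $C^*$-algebra, $S\colon\A\to F(\N)$ is a bounded linear operator, and $\bu\in\A^n$, then
		\begin{equation*}
			\norm{\kappa(S\bu)}_F\le C\norm{S}\,\norm{\bu}_{RC}.
		\end{equation*}
		\item\label{Kr2} If $E$ is a symmetric quasi-Banach space, $T\colon E(\M)\to F(\N)$ is a bounded linear operator, and $\bx\in E(\M)^n$, then
		\begin{equation*}
			\norm{\kappa(T\bx)}_F\le CK_E\norm{T}\,\norm{\kappa(\bx)}_E .
		\end{equation*}
	\end{enumerate}
\end{theorem}

Before the proof, we show that $\kappa$ can be estimated by testing against other sequences.

\begin{lemma}\label{LemmaTesting}
	\leavevmode
	\begin{enumerate}
		\item\label{Test1} If $\bx\in L^1(\N)^n$, then $\int_0^\infty\kappa(\bx)\le4\norm{\bx}_{R+C}$.
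		\item\label{Test2} If $\by\in(L^1(\N)+\N)^n$ and $t>0$, then
		\begin{equation*}
			\int_0^t\kappa(\by)\le4\sup\big\{|\langle\by,\bz\rangle|;\ \bz\in(L^1(\N)\cap\N)^n,\ \norm{\bz}_{RC}\le1,\ \norm{\bz}_{R+C}\le t\big\}.
		\end{equation*}
	\end{enumerate}
\end{lemma}

\begin{proof}
	For \ref{Test1}, let $\bx=\by+\bz$ and $a=(\sum y_iy_i^*)^{1/2}$. Given $\lambda>0$, put
	\begin{equation*}
		e=\chi_{[0,\lambda]}(a),\qquad b=\sum y_i^*ey_i,\qquad p=e\wedge\chi_{[0,\lambda^2]}(b).
	\end{equation*}
	Then $\sum py_ipy_i^*p\le pa^2p\le\lambda^2$ and $\sum py_i^*py_ip\le pbp\le\lambda^2$, so $\norm{p\by p}_{RC}\le\lambda$. Since $\tau(b)=\tau(a^2e)$, Chebyshev's inequality gives
	\begin{equation*}
		|\{\kappa(\by)>\lambda\}|\le\tau(1-p)\le\tau(1-e)+\lambda^{-2}\tau(a^2e)=\tau\big(\min\{1,\lambda^{-2}a^2\}\big).
	\end{equation*}
	Integration over $\lambda$ yields $\int_0^\infty\kappa(\by)\le2\tau(a)$. By taking adjoints we also get $\int_0^\infty\kappa(\bz)\le2\tau((\sum z_i^*z_i)^{1/2})$. Using the infimum of two projections, we see that $\kappa(2s;\bx)\le\kappa(s;\by)+\kappa(s;\bz)$. These three estimates prove \ref{Test1}.

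	For \ref{Test2}, denote the supremum by $m$ and note that it is finite. It is the norm of the functional $\langle\by,\cdot\rangle$ on $Z=(L^1(\N)\cap\N)^n$, where $Z$ is viewed as the diagonal in the $\ell^\infty$-sum of $(\N^n,\norm{\cdot}_{RC})$ and $(L^1(\N)^n,t^{-1}\norm{\cdot}_{R+C})$. By the Hahn--Banach theorem, there are $\mathbf b\in\N^n$ and $\theta\ge0$ with $\theta+t\norm{\mathbf b}_{RC}\le m$ such that $\mathbf c=\by-\mathbf b$ satisfies
	\begin{equation*}
		|\langle\mathbf c,\bz\rangle|\le\theta\norm{\bz}_{RC}\qquad\text{for all }\bz\in Z.
	\end{equation*}
	Testing with sequences that have a single non-zero entry shows that each $c_i$ lies in $L^1(\N)$. The inequality then extends to all $\bz\in\N^n$: apply it to $p\bz p$ and let $p$ increase to $1$ through projections of finite trace. Hence $\norm{\mathbf c}_{R+C}\le\theta$. Since $\kappa(\by)\le\kappa(\mathbf c)+\norm{\mathbf b}_{RC}$, part \ref{Test1} gives
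	\begin{equation*}
		\int_0^t\kappa(\by)\le4\theta+t\norm{\mathbf b}_{RC}\le4m.\qedhere
	\end{equation*}
\end{proof}

We now apply the representation theorem to the testing sequences.

\begin{proposition}\label{PropositionDual}
	Let $F$ be an r.i.~Banach function space and $\by\in F(\N)^n$. Then
	\begin{equation*}
		\norm{\kappa(\by)}_F\le1600\,\sup|\langle\by,R\bv\rangle|,
	\end{equation*}
	where the supremum is taken over all von Neumann algebras $\B$, all linear contractions $R\colon\B\to F'(\N)$, and all $\bv\in\B^n$ with $\norm{\bv}_{RC}\le1$.
\end{proposition}

\begin{proof}
	Let $w=\sum_{j=1}^Jc_j\chi_{(0,t_j)}$ be as in \eqref{EqAssociate}. By Lemma~\ref{LemmaTesting}\ref{Test2}, there are sequences $\bz^j$ with
	\begin{equation*}
		\norm{\bz^j}_{RC}\le1,\qquad\norm{\bz^j}_{R+C}\le t_j,\qquad\langle\by,\bz^j\rangle\ge\frac15\int_0^{t_j}\kappa(\by).
	\end{equation*}
	The function $g_j(s)=\kappa(s;\bz^j)+\exp(-s/t_j)$ is at most $2$, and its integral is at most $5t_j$ by Lemma~\ref{LemmaTesting}\ref{Test1}. We apply Theorem~\ref{TheoremRepresentation} to $\bz^j$ and $g_j$. It provides a linear map $R_j$ on $\B_j=\ell^\infty(\Z;\N)$ and a sequence $\bv^j$ such that $\norm{\bv^j}_{RC}\le1$, $R_j\bv^j=\bz^j$, and
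	\begin{equation*}
		\int_0^s\mu(R_jv)\le\min\{16s,320t_j\}\norm{v}\le320\min\{s,t_j\}\norm{v}\qquad\text{for all }s>0.
	\end{equation*}
	Put $\B=\B_1\oplus\dots\oplus\B_J$, $\bv=\bv^1\oplus\dots\oplus\bv^J$, and
	\begin{equation*}
		R(v^1,\dots,v^J)=\frac1{320}\sum_{j=1}^Jc_jR_jv^j .
	\end{equation*}
	If $\norm{v}\le1$, then $\int_0^s\mu(Rv)\le\sum c_j\min\{s,t_j\}=\int_0^sw$ for all $s$, that is, $Rv\prec w$. Thus $R$ is a contraction into $F'(\N)$. Moreover, $\norm{\bv}_{RC}\le1$ and
	\begin{equation*}
		\langle\by,R\bv\rangle=\frac1{320}\sum_{j=1}^Jc_j\langle\by,\bz^j\rangle\ge\frac1{1600}\int_0^\infty\kappa(\by)\,w .
	\end{equation*}
	It remains to take the supremum over $w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TheoremKrivine}]
	Let $\B$, $R$, and $\bv$ be as in Proposition~\ref{PropositionDual}. The bilinear form $(u,v)\mapsto\tau((Su)(Rv))$ on $\A\times\B$ has norm at most $\norm{S}$. By Theorem~\ref{TheoremCstar}\ref{Cstar1}, $|\langle S\bu,R\bv\rangle|\le2\norm{S}\norm{\bu}_{RC}$. This proves \ref{Kr1} with $C=3200$. For \ref{Kr2}, write $\bx=S\bu$ as in Corollary~\ref{CorollaryRepresentation}, apply \ref{Kr1} to $TS$, and let $\delta\to0$.
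\end{proof}

Thus, for an r.i.~Banach function space $F$, the quantity $\norm{\kappa(\by)}_F$ is equivalent, with absolute constants, to the infimum of $\norm{S}$ over all representations $\by=S\bu$ with $\norm{\bu}_{RC}\le1$.

\subsection{Rademacher averages}\label{SectionRademacher}
The following theorem provides the description requested in \cite[Problem~1.4]{LPX}.

\begin{theorem}\label{TheoremRademacher}
	Let $E$ be an r.i.~Banach function space and $\bx\in E(\M)^n$. Then
	\begin{equation*}
		\norm{\kappa(\bx)}_E\le C\,\Ex\Big\lVert\sum\varepsilon_ix_i\Big\rVert_{E(\M)}
	\end{equation*}
	with an absolute constant $C$. If $E$ is $q$-concave with constant $M$ for some $q<\infty$, then also
	\begin{equation*}
		\Ex\Big\lVert\sum\varepsilon_ix_i\Big\rVert_{E(\M)}\le C_qM^2\norm{\kappa(\bx)}_E,
	\end{equation*}
	where $C_q$ depends only on $q$.
\end{theorem}

\begin{proof}
	Let $R\colon\B\to E'(\M)$ and $\bv$ be as in Proposition~\ref{PropositionDual}. The functionals $\phi_i(v)=\tau(x_iRv)$ satisfy $\norm{\sum\varepsilon_i\phi_i}\le\norm{\sum\varepsilon_ix_i}_{E(\M)}$ for every choice of signs. Hence Theorem~\ref{TheoremCstar}\ref{Cstar3} gives the first inequality with $C=1600\beta$.

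	Assume now that $E$ is $q$-concave. For every integer $m\ge1$, a non-negative non-increasing function $f\in E$ is equimeasurable with the sum of $m$ disjointly supported copies of $D_mf$. Therefore
	\begin{equation}\label{EqCompression}
		\norm{D_mf}_E\le Mm^{-1/q}\norm{f}_E .
	\end{equation}
	Let $g=\kappa(\bx)+h$, where $h\in E$ is strictly positive and non-increasing. We keep the notation $d_k$, $e_k$, $p_k$, and $x_{i,k}$ of Section~\ref{SectionRepresentation}. By \eqref{EqCompression}, the function $g$ tends to zero at infinity, so the numbers $s_k=8d_{k-1}$ are finite. By \eqref{EqChain}, $2\tau(p_k)\le s_k$.

	Put $X=\sum_i\varepsilon_ix_i$ and $X_k=\sum_i\varepsilon_ix_{i,k}$. Since $X=\sum_kX_k$ in measure, we have $X\prec G$, where $G=\sum_k\mu(X_k)$. The two expressions in \eqref{EqTelescope}, together with \eqref{EqChain}, show that
	\begin{equation*}
		\norm{(x_{i,k})_i}_{RC}\le2^{k+1},\qquad\sum_i\norm{x_{i,k}}_2^2\le2\cdot4^k\tau(p_k)\le4^ks_k,\qquad\mu(t;X_k)=0\ \text{ for }t\ge s_k.
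	\end{equation*}
	Let $r=q+1$. By the first two estimates, both square functions of $(x_{i,k})_i$ that appear in \eqref{EqKhintchine} have $L^r$-norm at most $2^{k+1}s_k^{1/r}$. As $\mu(t;X_k)\le t^{-1/r}\norm{X_k}_r$, Minkowski's inequality gives
	\begin{equation*}
		\big(\Ex\,G(t)^r\big)^{1/r}\le B_r\sum_{k:\,s_k>t}2^{k+1}\Big(\frac{s_k}t\Big)^{1/r}.
	\end{equation*}
	We group the terms according to the integer $j\ge0$ for which $2^jt<s_k\le2^{j+1}t$. In the $j$-th group we have $d_{k-1}>2^{j-3}t$, hence $2^{k-1}<g(2^{j-3}t)$. The sum of $2^{k+1}$ over this group is thus at most $8g(2^{j-3}t)$. Consequently,
	\begin{equation*}
		(\Ex\,G^r)^{1/r}\le16B_r\sum_{j\ge0}2^{j/r}D_{2^j}D_{1/8}\,g .
	\end{equation*}
	Using $X\prec G$, the $q$-concavity of $E$, \eqref{EqCompression}, and \eqref{EqDilation}, we conclude that
	\begin{equation*}
		\Ex\norm{X}_{E(\M)}\le\big(\Ex\norm{G}_E^q\big)^{1/q}\le M\big\lVert(\Ex\,G^r)^{1/r}\big\rVert_E\le128B_rM^2\norm{g}_E\sum_{j\ge0}2^{j(1/r-1/q)}.
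	\end{equation*}
	The series converges, and $\norm{h}_E$ may be taken arbitrarily small.
\end{proof}

\subsection{The case of sequence spaces}
We have worked with function spaces over $(0,\infty)$, but the main results also cover ideals of operators on a Hilbert space $H$. Let $E$ be an r.i.~quasi-Banach function space over $\mathbb N$ in the sense of \cite{MNPT}, and let $\mathcal S_E$ be the space of operators whose sequence of singular values belongs to $E$. By \cite[Theorem~3.1]{MNPT}, there is an r.i.~quasi-Banach function space $\overline E$ over $(0,\infty)$ such that $C_{\overline E}\le4C_E^2$ and $\norm{f}_E=\norm{\mu(f)}_{\overline E}$ for all sequences $f$. Hence $\mathcal S_E=\overline E(B(H))$ with equal quasinorms, and Theorem~\ref{TheoremGrothendieck} applies to $\mathcal S_E$.

If $E$ is normed and $2$-convex with constant one, then $\mathcal S_{E_{(2)}}$ is a Banach space. This is the only additional fact used in the proof of Theorem~\ref{TheoremFactorisation}. That theorem therefore holds for the ideals $\mathcal S_E$ as well, with different absolute constants and with no separability assumption.

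\end{document}
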